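\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\ve}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Scattering and Gaussian asymptotics]{Scattering and Gaussian asymptotics
for stochastic Schr\"odinger equations with stationary noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

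\begin{abstract}
We study the long-time behaviour of Schr\"odinger equations with a conservative
multiplicative noise which is white in time and homogeneous in space. The noise is
fixed, does not decay, and has arbitrary strength. For the linear equation we prove,
in every dimension, the Gaussian conjecture of wave propagation in random media:
beams, plane waves and spherical waves converge after rescaling to complex Gaussian
fields, together with all moments. For the defocusing equation in three dimensions
with mass-supercritical exponent $7/3<\alpha<25/7$, which includes the cubic case, we
prove that all solutions with data in the pseudo-conformal space scatter almost surely
to solutions of the linear stochastic equation. Their asymptotic value distribution is
Gaussian and depends on the initial datum only through its mass.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{Sec-Intro}

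The subject of this paper is the asymptotic behaviour, as $t\to\infty$, of solutions to
\begin{equation}\label{eq}
\begin{split}
 i\,dX&=-\tfrac12\Delta X\,dt+\lambda F(X)\,dt-i\mu X\,dt-\sum_{k\ge1}Xe_k\,d\beta_k(t),\\
 X(0)&=X_0,
\end{split}
\end{equation}
on $\R^d$, where $F(u)=|u|^{\alpha-1}u$. The equation is linear for $\lambda=0$ and
defocusing for $\lambda=1$. The $\beta_k$ are independent real Brownian motions on a
stochastic basis $(\Omega,\mathscr F,(\mathscr F_t),\mathbb P)$, the $e_k$ are real
functions, and the last term is an It\^o differential. We assume that the field
$W=\sum_ke_k\beta_k$ is spatially homogeneous, with covariance function $Q$, and we put
$\mu=Q(0)/2$. The mass $|X(t)|_2^2$ is then conserved. Equations of this type model
thermal fluctuations in molecular aggregates \cite{BCIRG}. For $\lambda=0$, \eqref{eq} is
the It\^o--Schr\"odinger equation \cite{DP}, the standard model for beams in a random
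medium, in which $t$ is the distance of propagation.

Herr, R\"ockner and Zhang \cite{HRZ} asked whether scattering survives thermal
fluctuations. They proved that it does if the quadratic variation of the noise is finite
on $[0,\infty)$, and they pointed out that their main tool, global pathwise Strichartz
estimates, cannot be expected for stationary noise. The critical exponents were treated in
\cite{Z}, and noise with slow decay in time in \cite{FZ}. For noise which is stationary
in time, but small and localized in space, linear decay was proved in \cite{FX}, and
scattering for the mass-critical equation in $\R^3$ in \cite{FXZ}. In all these cases the
solution eventually ceases to feel the noise.

This never happens for homogeneous noise. The mean energy grows linearly in time, and the
wave spreads over distances of order $t^{3/2}$, see \cite{JK,F}. So the free flow has to be
replaced by the linear stochastic flow, and two questions arise. What do linear solutions
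look like at large times? Do nonlinear solutions behave in the same way?

The expected answer to the first question is known as the Gaussian conjecture. It says that
the wave becomes a circular complex Gaussian field, so that the intensity $|X|^2$ is
exponentially distributed and the scintillation index
${\rm Var}(|X|^2)/(\E|X|^2)^2$ tends to one. Formal derivations go back to the 1970s
\cite{ZKT,D}, and further evidence, based on the stationary moment equations, is given in
\cite{FPS}. Rigorous results have been obtained in scaling limits in which the noise
becomes weak as the distance grows. We refer to \cite{GS} for the fourth moment, to
\cite{GK} for the wave in Fourier variables, and to the work of Bal and Nair \cite{BN},
which is closest to ours, for all moments of the field. As far as we know, the conjecture
has been open for a fixed noise.

The difficulty is that a fixed noise provides no small parameter. The $2m$-th moments solve
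a dissipative $2m$-body Schr\"odinger equation, which is explicitly solvable only for $m=1$.
In the nonlinear problem there is a further obstacle. For $\alpha>1+4/d$ the deterministic
scattering theory rests on a uniform bound in $H^1$, which is false here.

In the present work we prove the Gaussian conjecture for every fixed noise with a smooth,
rapidly decaying covariance, in all dimensions. We then answer the second question for
large data in $\R^3$, in a range of mass-supercritical exponents containing $\alpha=3$.

We write $S(t)=e^{it\Delta/2}$, $|\cdot|_2$ for the $L^2$-norm, $(g,f)=\int gf\,dx$ for the
bilinear pairing, and $\Sigma=\{u\in H^1:|\cdot|u\in L^2\}$. We fix a real even function
$\chi\in C_c^\infty(\R^d)$ which equals $1$ on the unit ball, and set $P_K=\chi(-i\nabla/K)$.

\begin{definition}
A solution to \eqref{eq} is an adapted process $X$ with continuous paths in $L^2$, such that
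a.s. $\lambda F(X)\in L^1_{loc}([0,\infty);L^2)$ and, for all $t\ge0$,
\[
 X(t)=S(t)X_0-\int_0^tS(t-s)\big(i\lambda F(X)+\mu X\big)ds
 +i\sum_k\int_0^tS(t-s)(Xe_k)\,d\beta_k(s).
\]
\end{definition}

The following assumption is in force throughout the paper.
\begin{itemize}
\item[(H0)] $\sum_ke_k(x)e_k(y)=Q(x-y)$, where $Q\not\equiv0$ is a Schwartz function.
\end{itemize}
Thus $Q(x)=\int e^{i\xi\cdot x}\nu(d\xi)$, where $\nu$ has an even nonnegative Schwartz
density. The matrix $\Gamma=-\nabla^2Q(0)$ is positive definite. We denote by $\varrho$ the
centred Gaussian density on $\R^d$ with covariance $\Gamma/3$.

\begin{theorem}\label{Thm-GWP}
$(i)$. Let $\lambda=0$, $d\ge1$. For each datum $f\in L^2$ there is a unique solution
$U(t)f$. Almost surely, $(U(t))_{t\ge0}$ is a strongly continuous family of linear
isometries of $L^2$.

$(ii)$. Let $\lambda\in\{0,1\}$, $d=3$, $7/3<\alpha<11/3$ and $X_0\in H^1$. There is a unique
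solution with paths in $C([0,\infty);H^1)\cap L^{8/3}_{loc}([0,\infty);W^{1,4})$. It conserves
the mass. With $H(u)=|\nabla u|_2^2+\frac{4\lambda}{\alpha+1}|u|_{L^{\alpha+1}}^{\alpha+1}$, we
have for $m\ge1$ and $T>0$
\begin{align}
 \E\sup_{t\le T}H(X(t))^m&\le C_m\big(H(X_0)+T|X_0|_2^2\big)^m,\label{energy}\\
 \E\int_0^T|X(t)|_{L^4}^4dt&\le C(X_0)(1+T)^{1/2}.\label{morawetz}
\end{align}
\end{theorem}

The proof uses standard arguments and is given in the Appendix.

Our first main result gives the size of the matrix elements of $U(t)$ and shows that they
obey Wick's rule asymptotically. No localization or regularity of the vectors is required.

\begin{theorem}\label{Thm-Wick}
Let $d\ge1$ and $Z_t(g,f):=t^d(g,U(t)f)$ for $f,g\in L^2$.

$(i)$. For $1\le m<\infty$ and $t>0$ we have $\|Z_t(g,f)\|_{L^m(\Omega)}\le C_m|f|_2|g|_2$.

$(ii)$. Let $m,n\ge0$ be integers, $Z_j=Z_t(g_j,f_j)$ and $Z_l'=Z_t(g_l',f_l')$. Then
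\begin{equation}\label{wick}
 \E\prod_{j=1}^mZ_j\prod_{l=1}^n\ol{Z_l'}
 -\delta_{mn}\sum_{\pi\in S_m}\prod_{j=1}^m\E\,Z_j\ol{Z'_{\pi(j)}}\to0,\quad\text{as }t\to\infty,
\end{equation}
uniformly over all $f_j,g_j,f_l',g_l'$ in the unit ball of $L^2$.
\end{theorem}

The Gaussian conjecture follows from this. Below, $U(t)1$ is the solution with constant
datum, and $G(t,x,y)=U(t)\delta_y(x)$ is the fundamental solution. Both are
$L^2(\Omega)$-limits of solutions with truncated data, see Section \ref{Sec-Speckle}.

\begin{theorem}\label{Thm-Speckle}
Let $d\ge1$. As $t\to\infty$, each of the following fields converges to the centred circular
complex Gaussian field with the stated covariance. The convergence holds for the finite
dimensional distributions and for all mixed moments. We write $w=y-y'$.

$(i)$. (Beams.) For a Schwartz function $f$, the field
$(x,y)\mapsto t^{3d/4}U(t)f(t^{3/2}x+t^{-1/2}y)$, with covariance
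\[
 1_{\{x=x'\}}\,|f|_2^2\,\varrho(x)\exp\big(\tfrac{3i}2x\cdot w-\tfrac18w\cdot\Gamma w\big).
\]

$(ii)$. (Plane waves.) The field $y\mapsto U(t)1(t^{-1/2}y)$, with covariance
$\exp(-\frac12w\cdot\Gamma w)$.

$(iii)$. (Spherical waves.) The field $y\mapsto(2\pi t)^{d/2}G(t,t^{-1/2}y,0)$, with covariance
$\exp(-\frac16w\cdot\Gamma w)$.

In particular, the scintillation index tends to one in all three cases. Moreover,
\begin{equation}\label{green}
 \sup_{x,y}\|G(t,x,y)\|_{L^m(\Omega)}\le C_mt^{-d/2},\qquad t\ge1,\quad m<\infty.
\end{equation}
\end{theorem}

We turn to the nonlinear equation. Neither the datum nor the noise has to be small.

\begin{theorem}\label{Thm-Sca}
Let $\lambda=1$, $d=3$, $7/3<\alpha<25/7$ and $X_0\in\Sigma$.

$(i)$. Almost surely there exists $X_+\in L^2$ such that
\begin{equation}\label{sca}
 \lim_{t\to\infty}|X(t)-U(t)X_+|_2=0.
\end{equation}

$(ii)$. Let $\phi:\R^d\times\mathbb C\to\R$ be bounded and Lipschitz, with $\phi(x,\cdot)=0$ for
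large $|x|$. Let $\mathcal N$ be a circular complex Gaussian variable with
$\E|\mathcal N|^2=1$. Then, in probability,
\begin{equation}\label{rayleigh}
 \lim_{t\to\infty}\int\phi\big(x,t^{3d/4}X(t,t^{3/2}x)\big)dx
 =\int\E\,\phi\big(x,|X_0|_2\sqrt{\varrho(x)}\,\mathcal N\big)dx.
\end{equation}
\end{theorem}

\begin{remark}
The left-hand side of \eqref{rayleigh} contains no expectation, so the Gaussian law is
visible in a single realization. The proof also gives \eqref{rayleigh} for $\lambda=0$, all
$d\ge1$ and all $X_0\in L^2$.
\end{remark}

\begin{remark}
By \eqref{sca} and Theorem \ref{Thm-Wick} $(i)$, applied conditionally on $\mathscr F_n$ with
$n$ large, $(g_t,X(t))\to0$ in probability for all deterministic unit vectors $g_t$. Hence, if
$X_0\ne0$, $U(t)$ cannot be replaced in \eqref{sca} by $S(t)$, or by any other deterministic
family of unitary operators.
\end{remark}

\begin{remark}
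The restrictions $d=3$ and $\alpha<25/7$ arise when \eqref{morawetz} is interpolated with the
growing bound \eqref{energy}. We do not know whether Theorem \ref{Thm-Sca} holds up to the
energy-critical exponent.
\end{remark}

Let us describe the proofs. The $2m$-th moments evolve under a contraction semigroup $\Phi_t$
on $L^2(\R^{2dm})$. Its absorbing potential vanishes exactly where the $2m$ points are
matched in pairs. Each matching $\pi$ has an explicit semigroup $\Psi_t^\pi$, in which
different pairs do not interact. That these matchings should dominate is the classical
heuristic of \cite{ZKT,D}. We regard them as the channels of a many-body scattering problem
and prove asymptotic completeness in operator norm:
\begin{equation}\label{complete}
 \Big\|\Phi_t-\sum_\pi\Psi_t^\pi\Big\|_{L^2\to L^2}\to0 .
\end{equation}
Within one channel we use Cook's method, and different channels are separated by the
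uncertainty principle.

The error in \eqref{complete} comes with no rate, whereas the moments have size $t^{-2dm}$.
The main observation is that no rate is needed. By mass conservation, $\Phi_t$ preserves a
convex set on which each $\Psi_t^\pi$ decays at the optimal rate, and \eqref{complete}
transfers this decay to $\Phi_t$ by induction on dyadic times.

For Theorem \ref{Thm-Sca} we combine a dispersive estimate derived from \eqref{green} with the
interaction Morawetz estimate of \cite{CKSTT}, in the spirit of Lin and Strauss \cite{LS}.
Estimate \eqref{morawetz} gives smallness only on average in time. We use it to select one
time at which the whole past has little influence on the future. The continuity argument
started there tolerates polynomial growth of the $H^1$-norm.

The paper is organized as follows. Theorems \ref{Thm-Wick}, \ref{Thm-Speckle} and
\ref{Thm-Sca} are proved in Sections \ref{Sec-Wick}, \ref{Sec-Speckle} and \ref{Sec-Sca},
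respectively. Section \ref{Sec-Disp} contains the dispersive estimate used in Section
\ref{Sec-Sca}, and the Appendix contains the proof of Theorem \ref{Thm-GWP}.

\section{Gaussian asymptotics of the propagator}\label{Sec-Wick}

Fix $m,n\ge0$ with $m+n\ge1$. Constants in this section depend only on $d,m,n,Q$. We write
$\|\cdot\|$ for the norm of $L^2(\R^{dm}_x\times\R^{dn}_y)$ and for the corresponding operator
norm. Set $R_t=e^{\frac{it}2(\Delta_x-\Delta_y)}$ and
\[
 V(x,y)=\frac12\int\Big|\sum_{j=1}^me^{i\xi\cdot x_j}-\sum_{l=1}^ne^{i\xi\cdot y_l}\Big|^2\nu(d\xi)
 =\frac12\sum_k\Big(\sum_je_k(x_j)-\sum_le_k(y_l)\Big)^2 .
\]
Since $V$ is bounded and nonnegative, $\frac i2(\Delta_x-\Delta_y)-V$ generates a contraction
semigroup $\Phi_t$, and
\begin{equation}\label{dissip}
 2\int_0^\infty\|V^{1/2}\Phi_sh\|^2ds\le\|h\|^2 .
\end{equation}
Apply It\^o's product rule to the processes $S(-t)U(t)f_j$ and $\ol{S(-t)U(t)f_l'}$. The
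stochastic integrals are martingales by mass conservation, and we obtain the well-known moment
equation
\begin{equation}\label{moment}
 \Phi_t\Big(\bigotimes_jf_j\otimes\bigotimes_l\ol{f_l'}\Big)
 =\E\Big[\bigotimes_jU(t)f_j\otimes\bigotimes_l\ol{U(t)f_l'}\Big].
\end{equation}

If $m=n$ and $\pi\in S_m$, we put $r^\pi=(x_j-y_{\pi(j)})_{j\le m}\in\R^{dm}$.

\begin{lemma}\label{Lem-V}
If $m\ne n$, then $\inf V>0$. If $m=n$ and $\delta>0$, then $V$ has a positive lower bound on
the set $\{\min_\pi|r^\pi|>\delta\}$.
\end{lemma}

{\bf Proof.}
Take a sequence of configurations along which $V\to0$. After passing to a subsequence, the
difference of any two of the $m+n$ points either converges or tends to infinity. This divides
the points into clusters. After a translation, the signed measure
$\sum\delta_{x_j}-\sum\delta_{y_l}$ of a cluster $c$ converges to a finitely supported measure
$\sigma_c$. Since $Q$ vanishes at infinity, $2V\to\sum_c\int|\wh{\sigma_c}|^2d\nu$. Hence each
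$\wh{\sigma_c}$ vanishes on a nonempty open set, and $\sigma_c=0$ by analyticity. It follows
that $m=n$ and that $r^\pi\to0$ for some $\pi$. \hfill$\square$\medskip

For $m\ne n$ we get $\|\Phi_t\|\le e^{-ct}$, which proves \eqref{wick} in this case. From now
on $m=n$.

\subsection{The channel semigroups}
Let $D=Q(0)-Q$, so that $D(x)\ge c\min\{1,|x|^2\}$. Given $\pi$, use the coordinates $r=r^\pi$
and $z_j=(x_j+y_{\pi(j)})/2$. Expanding the square gives $V=\sum_jD(r_j)+B_\pi$, where
\begin{equation}\label{B}
 B_\pi=2\sum_{j\ne l}\int\sin\frac{\xi\cdot r_j}2\,\sin\frac{\xi\cdot r_l}2\,
 e^{i\xi\cdot(z_j-z_l)}\nu(d\xi),\qquad|B_\pi|\le C\min\{1,|r|^2\}.
\end{equation}
Let $\Psi_t^\pi$ be the semigroup generated by $\frac i2(\Delta_x-\Delta_y)-\sum_jD(r_j)$. It is
the tensor product of $m$ copies of the semigroup in \eqref{moment} for a single pair. Both
$\Phi_t$ and $\Psi_t^\pi$ are symmetric with respect to the bilinear pairing, and
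\begin{equation}\label{duh}
 \Psi_s^\pi-\Phi_s=\int_0^s\Phi_{s-v}B_\pi\Psi_v^\pi\,dv=\int_0^s\Psi_v^\pi B_\pi\Phi_{s-v}\,dv .
\end{equation}

Let $\cA_\pi h(r,\eta)=\int h\,e^{-i\eta\cdot z}dz$. This is a multiple of a unitary map. Since
$\Delta_x-\Delta_y=2\nabla_z\cdot\nabla_r$, we have
$\cA_\pi R_th(r,\eta)=\cA_\pi h(r-t\eta,\eta)$ and
\begin{equation}\label{Psi}
\begin{split}
 \cA_\pi\Psi_t^\pi h(r,\eta)&=b_t(r,\eta)\,\cA_\pi h(r-t\eta,\eta),\\
 b_t(r,\eta)&:=\exp\Big(-\sum_j\int_0^tD(r_j-s\eta_j)ds\Big).
\end{split}
\end{equation}
Note that $b_t(r+t\eta,\eta)=b_t(r,-\eta)$. On the first or on the last quarter of $[0,t]$ we
have $|r-s\eta|\ge\frac12\max\{|r|,|r-t\eta|\}$. Therefore
\begin{equation}\label{b}
 0\le b_t(r,\eta)\le e^{-ct|r|^2-ct^3|\eta|^2}+e^{-ct}.
\end{equation}

Let $\cK$ be the closed convex hull of all tensor products of $2m$ vectors from the unit ball
of $L^2(\R^d)$. It is invariant under complex conjugation. By \eqref{moment} and mass
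conservation, $\Phi_t\cK\subset\cK$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{K}
 \|\ff\|\le1\quad\text{and}\quad|\cA_\pi\ff|\le1\ \text{a.e.},\qquad\ff\in\cK,\ \pi\in S_m.
\end{equation}

\begin{lemma}\label{Lem-Psi}
For $t\ge1$, $s\ge0$ and $\ff,\bg\in\cK$,
\begin{align}
 \|\Psi_t^\pi\ff\|&\le Ct^{-dm},\label{P1}\\
 \|B_\pi\Psi_t^\pi\|=\|\Psi_t^\pi B_\pi\|&\le Ct^{-1-3d/4},\label{P2}\\
 \|\Psi_t^\pi\Phi_s-\Psi^\pi_{t+s}\|&\le Ct^{-3d/4},\label{P3}\\
 |(\bg,(\Psi_t^\pi\Phi_s-\Psi^\pi_{t+s})\ff)|&\le Cs\,t^{-2dm-1}.\label{P4}
\end{align}
\end{lemma}

{\bf Proof.}
Split $b_t=b'+b''$ into nonnegative parts bounded by the two terms in \eqref{b}. The part $b''$
gives an operator of norm $O(e^{-ct})$, so we only consider $b'$. Estimate \eqref{P1} follows
from \eqref{K} and $\int|b'|^2drd\eta\le Ct^{-2dm}$.

Fix $r$. After applying $\cA_\pi$, the term $(j,l)$ of \eqref{B} acts in $\eta$ as a convolution
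along the $d$-dimensional affine planes on which $\eta_j+\eta_l$ and the remaining components
of $\eta$ are fixed. Its kernel $\kappa$ has $L^1$- and $L^2$-norm at most $C|r|^2$. On each
such plane, Young's inequality gives
\[
 |\kappa*(b'\varphi)|_{L^2}\le|\kappa|_{L^2}|b'|_{L^2}|\varphi|_{L^2}
 \le C|r|^2e^{-ct|r|^2}t^{-3d/4}|\varphi|_{L^2}\le Ct^{-1-3d/4}|\varphi|_{L^2}.
\]
We square this and integrate over the planes and over $r$. This proves \eqref{P2}, the two
operators there being transposes of each other. Then \eqref{P3} follows from \eqref{P2} and
the last expression in \eqref{duh}.

The $L^1$-bound on $\kappa$ and \eqref{K} give $|\cA_\pi B_\pi\ff|\le C|r|^2$. By Plancherel's
theorem, \eqref{Psi} and the substitution $r\to r+t\eta$,
\[
 |(\bg,\Psi_t^\pi B_\pi\ff)|\le C\int|r|^2e^{-ct|r|^2-ct^3|\eta|^2}drd\eta+Ce^{-ct}\le Ct^{-2dm-1}.
\]
Since $\Phi_{s-v}\ff\in\cK$, \eqref{P4} follows from \eqref{duh}. \hfill$\square$

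\subsection{Asymptotic completeness}

\begin{proposition}\label{Prop-AC}
We have $\ve(t):=\|\Phi_t-\sum_\pi\Psi_t^\pi\|\to0$ as $t\to\infty$.
\end{proposition}

{\bf Proof.}
Fix $\delta\in(0,1)$. Let $I_\pi$ be the indicator function of $\{|r^\pi|\le\delta\}$, and let
$I$ be that of the union of these sets. Put $\Pi_\pi=I_\pi R_{-1}I_\pi R_1$. After applying
$\cA_\pi$, this is multiplication by the indicator function of
$\{|r|\le\delta,\ |r+\eta|\le\delta\}$.

{\it Step 1. Separation of the channels.} We claim that
\begin{equation}\label{uncert}
 \|I_\pi R_{-1}I_{\pi'}\|\le C\delta^d,\qquad\pi\ne\pi'.
\end{equation}
Choose $j$ such that $l=\pi(j)$ differs from $l'=\pi'(j)$. It suffices to estimate
\[
 1_{\{|x_j-y_l|\le\delta\}}\,R_{-1}\,1_{\{|x_j-y_{l'}|\le\delta\}}.
\]
The operator $R_{-1}$ is a product of commuting unitary factors, one for each of the $2m$
variables. The factor acting on $y_l$ commutes with the right cut-off. All other factors,
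except the one acting on $x_j$, commute with the left cut-off. So we may replace $R_{-1}$ by
$e^{-i\Delta_{x_j}/2}$. With the other variables frozen, what remains is an integral operator
with bounded kernel between two balls of radius $\delta$. This proves \eqref{uncert}.

Write $I=\sum_\pi I_\pi'$, where the $I_\pi'\le I_\pi$ are indicator functions of disjoint sets.
Then $I_\pi-I_\pi'=\sum_{\pi'\ne\pi}I_\pi I'_{\pi'}$. Expand $IR_{-1}I$. By \eqref{uncert} we may
drop the off-diagonal terms and replace $I'_\pi$ by $I_\pi$ in the diagonal ones, so that
\begin{equation}\label{S1}
 \Big\|IR_{-1}IR_1-\sum_\pi\Pi_\pi\Big\|\le C\delta^d .
\end{equation}

{\it Step 2. Evolution within one channel.} Functions in the range of $\Psi_v^\pi\Pi_\pi$ are
supported in $\{|r^\pi|\le(1+2v)\delta\}$. By \eqref{duh}, \eqref{B} and \eqref{P2}, for all
$\tau\ge0$,
\begin{equation}\label{S2}
 \|(\Phi_\tau-\Psi_\tau^\pi)\Pi_\pi\|
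 \le C\int_0^\infty\min\{\delta^2(1+v)^2,(1+v)^{-1-3d/4}\}dv=:\omega(\delta),
\end{equation}
and $\omega(\delta)\to0$ as $\delta\to0$. Moreover, \eqref{Psi} and \eqref{b} give
\begin{equation}\label{S3}
 \|\Psi_\tau^\pi(1-\Pi_\pi)\|\le2e^{-c\delta^2\tau},\qquad\tau\ge1 .
\end{equation}

{\it Step 3. Every state enters the channels.} Let $\|h\|=1$ and $t\ge2$. By \eqref{dissip} and
averaging, there is $s\in[0,t/2]$ such that $h_*=\Phi_sh$ satisfies
\[
 \|V^{1/2}h_*\|^2+\|V^{1/2}\Phi_1h_*\|^2+\int_0^1\|V^{1/2}\Phi_vh_*\|^2dv\le3/t .
\]
Duhamel's formula gives $\|R_1h_*-\Phi_1h_*\|\le Ct^{-1/2}$. Hence, by Lemma \ref{Lem-V},
\[
 \|(1-I)h_*\|+\|(1-I)R_1h_*\|\le C_\delta t^{-1/2}.
\]
Together with \eqref{S1}, this yields
$\|h_*-\sum_\pi\Pi_\pi h_*\|\le C\delta^d+C_\delta t^{-1/2}$.

Put $\tau=t-s\ge t/2$. We replace $\Phi_th=\Phi_\tau h_*$ successively by
\[
 \sum_\pi\Phi_\tau\Pi_\pi h_*,\qquad\sum_\pi\Psi_\tau^\pi\Pi_\pi h_*,\qquad
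 \sum_\pi\Psi_\tau^\pi\Phi_sh,\qquad\sum_\pi\Psi_t^\pi h .
\]
The four errors are bounded by the last estimate, \eqref{S2}, \eqref{S3} and \eqref{P3},
uniformly in $h$. Thus $\limsup_{t\to\infty}\ve(t)\le C(\delta^d+\omega(\delta))$. It remains to
let $\delta\to0$. \hfill$\square$\medskip

{\bf Proof of Theorem \ref{Thm-Wick}.}
$(i)$. Let $a(t)=t^{dm}\sup_{\ff\in\cK}\|\Phi_t\ff\|$. This function is locally bounded. Since
$\Phi_t\ff\in\cK$, \eqref{P1} gives for $t\ge1$
\[
 \|\Phi_{2t}\ff\|\le\sum_\pi\|\Psi_t^\pi\Phi_t\ff\|+\ve(t)\|\Phi_t\ff\|
 \le Ct^{-dm}+\ve(t)\|\Phi_t\ff\| .
\]
By Proposition \ref{Prop-AC}, $a(2t)\le C+\frac12a(t)$ for all large $t$. Hence $a$ is bounded,
that is,
\begin{equation}\label{nash}
 \|\Phi_t\ff\|\le Ct^{-dm},\qquad\ff\in\cK .
\end{equation}
It follows that $|(\bg,\Phi_t\ff)|=|(\Phi_{t/2}\bg,\Phi_{t/2}\ff)|\le Ct^{-2dm}$ for
$\ff,\bg\in\cK$. By \eqref{moment}, this bounds the $2m$-th moment of $Z_t(g,f)$ for every $m$.

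$(ii)$. Let $\ff,\bg\in\cK$, $\sigma\in(0,1/4)$, $s=\sigma t$ and $\tau=t-2s\ge t/2$. By
\eqref{nash},
\[
 (\bg,\Phi_t\ff)=(\Phi_s\bg,\Phi_\tau\Phi_s\ff)
 =\sum_\pi(\Phi_s\bg,\Psi_\tau^\pi\Phi_s\ff)+O\big(\ve(\tau)s^{-2dm}\big).
\]
By \eqref{P4}, each summand can be replaced by
$(\Phi_s\bg,\Psi^\pi_{\tau+s}\ff)=(\ff,\Psi^\pi_{\tau+s}\Phi_s\bg)$, and then by
$(\ff,\Psi_t^\pi\bg)$, with errors $O(\sigma t^{-2dm})$. Therefore
\[
 t^{2dm}\Big|(\bg,\Phi_t\ff)-\sum_\pi(\bg,\Psi_t^\pi\ff)\Big|
 \le C\sigma+C\sigma^{-2dm}\ve(\tau).
\]
For $\ff=\bigotimes f_j\otimes\bigotimes\ol{f_l'}$ and
$\bg=\bigotimes g_j\otimes\bigotimes\ol{g_l'}$, the left-hand side is the modulus of the
expression in \eqref{wick}. We let $t\to\infty$ and then $\sigma\to0$. \hfill$\square$

\section{Proof of Theorem \ref{Thm-Speckle}}\label{Sec-Speckle}

We first recall the classical description of the second moments. In this section $\cA$ and
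$b_t$ refer to $m=n=1$. Let $(s_j,\xi_j)$ be a Poisson process on $[0,t]\times\R^d$ with
intensity $ds\otimes\nu$, and set
\[
 L=\sum_j\xi_j,\qquad A=\sum_js_j\xi_j,\qquad\wt U(t)f(x)=e^{iL\cdot x}(S(t)f)(x-A).
\]
Then $\E e^{i(r\cdot L-\eta\cdot A)}=b_t(r,\eta)$. The variables $t^{-1/2}L$ and $t^{-3/2}A$ are
centred and their $j$-th cumulants are $O(t^{1-j/2})$, so all their moments are bounded for
$t\ge1$. Applying $\cA$ and using \eqref{moment} and \eqref{Psi}, we find
\begin{equation}\label{cov}
 \E\,U(t)f\otimes\ol{U(t)f'}=\E\,\wt U(t)f\otimes\ol{\wt U(t)f'} .
\end{equation}

This has two consequences. First, summing over an orthonormal basis gives
$\E|U(t)^*g|_2^2=|g|_2^2$. So, for each $t$, the isometry $U(t)$ is a.s. unitary. By uniqueness,
for fixed $s\le t$ the operator $U(t,s):=U(t)U(s)^*$ is the propagator started at time $s$. It
is independent of $\mathscr F_s$ and has the law of $U(t-s)$.

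Second, the map $(g,\wt U(t)f)\mapsto(g,U(t)f)$ extends to a linear $L^2(\Omega)$-isometry
$\iota$ on the closed span of these variables. We define $U(t)1(x)$ and $G(t,x,y)$ as the
images under $\iota$ of
\begin{equation}\label{explicit}
 \wt U(t)1(x)=e^{iL\cdot x},\qquad
 \wt U(t)\delta_y(x)=(2\pi it)^{-d/2}e^{iL\cdot x}e^{i|x-y-A|^2/2t}.
\end{equation}
The truncations below show that these variables lie in the domain of $\iota$. Since $\iota$ is
an isometry, all truncations which converge for $\wt U$ give the same limit for $U$.

We call a family of random variables $(\zeta_t)_{t\ge1}$ {\it admissible} if for all $t,R\ge1$
there are $f,g\in L^2$, depending on $t$ and $R$, such that
\[
 |f|_2|g|_2\le CR^d,\qquad\|\zeta_t-Z_t(g,f)\|_{L^2(\Omega)}\le C_NR^{-N}\quad\text{for all }N.
\]

\begin{lemma}\label{Lem-adm}
Let $f$ be a Schwartz function, and let $x,y$ depend on $t$ in an arbitrary way. The families
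$t^{3d/4}U(t)f(x)$, $U(t)1(x)$ and $t^{d/2}G(t,x,y)$ are admissible, with constants independent
of $x$ and $y$.
\end{lemma}

{\bf Proof.}
Let $K=R\sqrt t$, $v=(x-y)/t$ and $P^v=\chi((-i\nabla-v)/K)$. We use the approximations
\[
 t^{3d/4}P_KU(t)f(x),\qquad P_KU(t)\Big[\chi\Big(\frac{\cdot-x}{Kt}\Big)\Big](x),\qquad
 t^{d/2}P^vU(t)P^v\delta_y(x).
\]
The functions $P_K\delta_x$ and $P^v\delta_x$ have $L^2$-norm $CK^{d/2}$, so these three
variables have the required form. By \eqref{cov}, the errors may be computed with $\wt U$ in
place of $U$.

{\it Beams.} The multiplier $(1-\chi(\xi))|\xi|^{-2N}$, $N\ge1$, has an integrable kernel. So it
suffices to prove
\begin{equation}\label{deriv}
 \sup_x\E|\Delta^N\wt U(t)f(x)|^2\le C_Nt^{2N-3d/2}.
\end{equation}
The expectation is bounded by a finite sum of terms $C\,\E[|L|^{2j}\varphi(x-A)]$, where
$j\le2N$ and $\varphi=|S(t)\partial^\gamma f|^2$. Here $\wh\varphi$ is bounded in
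$L^1\cap L^\infty$ uniformly in $t$. Write $(A,L)=(A_1,L_1)+(A_2,L_2)$ as the sum of the
independent contributions of the two halves of $[0,t]$. As in \eqref{b}, for $l=1,2$,
\[
 \sup_x\E\varphi(x-A_l)\le C\int|\wh\varphi(\eta)|\big(e^{-ct^3|\eta|^2}+e^{-ct}\big)d\eta
 \le Ct^{-3d/2}.
\]
Now use $|L|^{2j}\le C(|L_1|^{2j}+|L_2|^{2j})$, and in the term containing $L_l$ condition on
$(A_l,L_l)$. Since $\E|L_l|^{2j}\le Ct^j$, this proves \eqref{deriv}.

For the other two cases, note that the event $\mathcal G=\{|L|\le K/4,\ |A|\le Kt/4\}$ has
probability $1-O(R^{-N})$ for every $N$. It is thus enough to show that the error is bounded,
and that it is $O(R^{-N})$ on $\mathcal G$. We use the following consequence of Taylor's
formula in $\tau$. If a Schwartz function $a$ equals $1$ near $\xi$, then
\begin{equation}\label{taylor}
 |S(\tau)a(\xi)-1|\le C_N|\tau|^N|\wh{\Delta^Na}|_{L^1}.
\end{equation}

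{\it Plane waves.} The approximation equals
\[
 e^{iL\cdot x}\Big[\chi\Big(\frac{-i\nabla+L}K\Big)S(t)\chi\Big(\frac\cdot{Kt}\Big)\Big](-A),
\]
which is bounded by $C|\wh\chi|_{L^1}$. On $\mathcal G$ the Fourier multiplier equals $1$ at
frequencies $|\xi|\le K/2$, so it can be removed with an error $O((K^2t)^{-N})$. What remains
is $e^{iL\cdot x}[S(K^{-2}t^{-1})\chi](-A/(Kt))$. By \eqref{taylor}, this is
$e^{iL\cdot x}+O((K^2t)^{-N})$.

{\it Spherical waves.} Let $a(\xi)=\chi((\xi+L-v)/K)\chi((\xi-v)/K)$. Completing the square in
the Fourier integral gives
\[
 P^v\wt U(t)P^v\delta_y(x)=\wt U(t)\delta_y(x)\cdot[S(-1/t)a](v-A/t).
\]
The last factor is bounded by $C|\wh a|_{L^1}\le C$. On $\mathcal G$ we have $a=1$ near $v-A/t$,
so this factor is $1+O((K^2t)^{-N})$ by \eqref{taylor}. \hfill$\square$\medskip

{\bf Proof of Theorem \ref{Thm-Speckle}.}
Let $\zeta_t$ be admissible, with approximations $\zeta_{t,R}$. The difference
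$\zeta_{t,2R}-\zeta_{t,R}$ is $O(R^{-N})$ in $L^2(\Omega)$ for all $N$. By Theorem
\ref{Thm-Wick} $(i)$ it is $O(R^d)$ in every $L^m(\Omega)$. H\"older's inequality and dyadic
summation give
\[
 \sup_{t\ge1}\|\zeta_t-\zeta_{t,R}\|_{L^m(\Omega)}\le C_mR^{-1}.
\]
Hence admissible families are bounded in every $L^m(\Omega)$, which proves \eqref{green}, and
\eqref{wick} extends to them. By the method of moments, it remains to compute the limiting
covariances.

In case $(i)$, let $z\pm r/2$ be the two points of evaluation. By \eqref{Psi}, the covariance is
\[
 (2\pi)^{-d}t^{3d/2}\int e^{iz\cdot\eta}\,b_t(r,\eta)\,\cA(f\otimes\ol f)(r-t\eta,\eta)\,d\eta ,
\]
where $\cA(f\otimes\ol f)$ is a Schwartz function with value $|f|_2^2$ at the origin. If
$x\ne x'$, then $|r|\to\infty$, and the limit is zero by \eqref{b}. If $x=x'$, then
$r=t^{-1/2}w$ and $t^{-3/2}z\to x$. We substitute $\eta\to t^{-3/2}\eta$ and note that
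\[
 b_t(t^{-1/2}w,t^{-3/2}\eta)\to
 \exp\Big(-\tfrac18w\cdot\Gamma w-\tfrac16(\eta-\tfrac32w)\cdot\Gamma(\eta-\tfrac32w)\Big).
\]
The term $e^{-ct}$ in \eqref{b} contributes $O(t^{3d/2}e^{-ct})$, and dominated convergence
applies to the rest. Fourier inversion gives the stated covariance.

In cases $(ii)$ and $(iii)$, let $r=t^{-1/2}w$. By \eqref{explicit} the covariances are
$b_t(r,0)$ and $e^{i(|y|^2-|y'|^2)/2t^2}b_t(r,r/t)$. Their limits are given by the last display
with $\eta=0$ and $\eta=w$, respectively. \hfill$\square$

\section{Scattering for the nonlinear equation}\label{Sec-Sca}

{\bf Proof of Theorem \ref{Thm-Sca} $(i)$.}
Constants may depend on $X_0$.

{\it Step 1. Exponents and averaged decay.} Let $\gamma=\frac32(\alpha-1)>2$. Since
$\alpha<25/7$, we can fix $q$ with $\max\{4,6\alpha/5\}<q<30/7$. Put
$\delta=\frac{30-7q}{16q}\in(0,\frac1{32})$. By \eqref{energy} and Sobolev's inequality,
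$\E\int_0^T|X|_{L^6}^6dt\le CT^4$ for $T\ge1$. Interpolation with \eqref{morawetz} gives
\begin{equation}\label{Lq}
 \frac1T\,\E\int_0^T|X(t)|_{L^q}^q\,dt\le CT^{-4q\delta},\qquad T\ge1 .
\end{equation}
For $\rho<6$ set $\theta=\frac32-\frac3\rho$ and $\epsilon=1-\theta>0$. We fix $\rho$ so close to
$6$ that
\[
 \alpha\rho'\le q\le\rho,\qquad\epsilon\le\delta,\qquad(\alpha+2)\epsilon\le(\gamma-2)\delta .
\]
Since $6/5<\rho'<2$, we have $X_0\in\Sigma\subset L^{\rho'}$. Define the continuous processes
\[
 h(t)=|F(X(t))|_{L^{\rho'}}=|X(t)|_{L^{\alpha\rho'}}^\alpha,\qquad
 J(t)=\int_0^t(t-s)^{-\theta}h(s)ds .
\]
H\"older's inequality and mass conservation give
\begin{equation}\label{h}
 h\le C|X|_{L^\rho}^p,\quad p=\frac{\gamma-\theta}\theta,\qquad\text{and}\qquad
 h\le C|X|_{L^q}^{p_1},\quad p_1=\frac{\gamma-\theta}{3/2-3/q}.
\end{equation}
Both $p$ and $p_1$ lie in $[\gamma-1,\alpha]\subset(1,q)$. By \eqref{Lq} and Jensen's
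inequality, $\E\int_0^Th\,dt\le CT^{1-4\delta}$. Summing over dyadic $T$, we obtain a.s.
\begin{equation}\label{avg}
 \int_0^Th(t)dt\le C(\omega)T^{1-3\delta},\qquad T\ge1 .
\end{equation}

{\it Step 2. Reduction to a scalar inequality.} Let $v(t)=U(t)^*X(t)$. It\^o's formula for the
inner products of $X(t)$ with $U(t)f$, where $f$ runs through an orthonormal basis, gives
\begin{equation}\label{v}
 v(t)=X_0-i\int_0^tU(s)^*F(X(s))ds .
\end{equation}
Almost surely $X(t)=U(t)v(t)$ for a.e. $t$, and hence for all $t$ by continuity.

For $t\ge1$ let $K=t^{3/\epsilon}$, so that $|(1-P_K)u|_{L^\rho}\le C_1t^{-3}|u|_{H^1}$. For
$s<t$ put
\[
 \Xi(t,s)=(t-s)^\theta\,|P_KU(t,s)F(X(s))|_{L^\rho}/h(s),
\]
with $\Xi=0$ if $h(s)=0$ or $F(X(s))\notin L^2$. Conditioning on $\mathscr F_s$ and applying
Proposition \ref{Prop-disp} below, we get $\|\Xi(t,s)\|_{L^m(\Omega)}\le C_mt^{\epsilon/2}$ for
all $m$. Hence $\Xi1_{\{\Xi>t^\epsilon\}}$ is $O(t^{-N})$ in $L^m(\Omega)$ for all $m$ and $N$,
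uniformly in $s$. Define
\begin{align*}
 y(t)={}&|P_KU(t)X_0|_{L^\rho}
 +C_1t^{-3}\Big(|X(t)|_{H^1}+\sum_{1\le n\le t}|U(t,n)X(n)|_{H^1}\Big)\\
 &+\int_0^t(t-s)^{-\theta}\,\Xi(t,s)1_{\{\Xi(t,s)>t^\epsilon\}}h(s)ds .
\end{align*}
We estimate the first term by Proposition \ref{Prop-disp}. Each $H^1$-norm is $O(t^{1/2})$ in
$L^m(\Omega)$, by \eqref{energy} for $\lambda=1$ and, conditionally on $\mathscr F_n$, for
$\lambda=0$. For the same reason all moments of $h$ grow at most polynomially. Therefore
\begin{equation}\label{y}
 \|y(t)\|_{L^m(\Omega)}\le C_mt^{-9/10},\qquad t\ge1,\quad m<\infty .
\end{equation}
Applying $P_KU(t)$ to \eqref{v}, we see that a.s., for a.e. $t\ge1$ and all integers
$1\le n\le t$,
\begin{equation}\label{scalar}
 \max\big\{|X(t)|_{L^\rho},\ |X(t)-U(t,n)X(n)|_{L^\rho}\big\}\le y(t)+t^\epsilon J(t).
\end{equation}

Fix $m>1/\epsilon$. By \eqref{y} and $p>1$, the function $s^{4/5}y(s)^p$ belongs to
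$L^m(1,\infty)$ a.s. By H\"older's inequality,
\begin{equation}\label{yint}
 \int_1^t(t-s)^{-\theta}y(s)^pds
 \le C(\omega)\big\|(t-s)^{-\theta}s^{-4/5}\big\|_{L^{m'}(0,t)}\le C(\omega)t^{-3/4}.
\end{equation}

{\it Step 3. Decay of $J$.} We fix $\omega$ such that \eqref{avg}, \eqref{scalar} and
\eqref{yint} hold, and we allow constants to depend on $\omega$. By \eqref{h}, for
$t\ge t_0\ge1$,
\begin{equation}\label{J}
 J(t)\le\int_0^{t_0}(t-s)^{-\theta}h(s)ds+Ct^{-3/4}
 +C\int_{t_0}^t(t-s)^{-\theta}(s^\epsilon J(s))^pds ,
\end{equation}
where $C$ does not depend on $t_0$. For $\delta\le a\le3/4$, the choice of $\epsilon$ gives
$p(a-\epsilon)\ge a+2\epsilon$, and so
\begin{equation}\label{gain}
 \int_1^t(t-s)^{-\theta}s^{p(\epsilon-a)}ds\le Ct^{-a-\epsilon}.
\end{equation}

By \eqref{avg}, the mean of $J$ over $[T,2T]$ is at most
$CT^{\epsilon-3\delta}\le CT^{-2\delta}$. Choose $t_0\in[T,2T]$ with $J(t_0)\le CT^{-2\delta}$.
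The first term in \eqref{J} is at most $J(t_0)$ for all $t\ge t_0$, and it is at most
$Ct^{-\theta}T^{1-3\delta}$ for $t\ge4T$. Thus it is bounded by $Ct^{-2\delta}$, with $C$
independent of $T$.

If $J(s)\le s^{-\delta}$ on $[t_0,t]$, then \eqref{J} and \eqref{gain} give
$J(t)\le Ct^{-\delta-\epsilon}$, again with $C$ independent of $T$. For $T$ large, this is less
than $t^{-\delta}$, and also $J(t_0)<t_0^{-\delta}$. By continuity, $J(t)\le t^{-\delta}$ for all
$t\ge t_0$.

Now keep $t_0$ fixed, so that the first term in \eqref{J} is $O(t^{-\theta})$. By \eqref{gain}, a
bound $J=O(t^{-a})$ with $\delta\le a\le3/4$ improves to $J=O(t^{-\min\{a+\epsilon,3/4\}})$.
After finitely many steps we obtain $J(t)=O(t^{-3/4})$.

{\it Step 4. Conclusion.} By \eqref{v}, \eqref{h} and \eqref{scalar}, for $t\ge n$,
\[
 |v(t)-v(n)|_2^2\le2\int_n^t|X(s)-U(s,n)X(n)|_{L^\rho}\,h(s)ds
 \le C\int_n^\infty\big(y(s)+s^\epsilon J(s)\big)^{p+1}ds .
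\]
Since $p+1>2$, the last integral is a.s. finite by \eqref{y} and Step 3. Hence $v(t)$ converges
in $L^2$ to some $X_+$, and \eqref{sca} follows. \hfill$\square$\medskip

{\bf Proof of Theorem \ref{Thm-Sca} $(ii)$.}
Let $\Lambda_t(u)=\int\phi(x,t^{3d/4}u(t^{3/2}x))dx$, and denote the right-hand side of
\eqref{rayleigh} by $\Lambda(|X_0|_2)$. The rescaling is an isometry of $L^2$, so
\begin{equation}\label{lip}
 |\Lambda_t(u)-\Lambda_t(u')|\le C|u-u'|_2 .
\end{equation}
A change of variables shows that, for fixed $n$, $\Lambda_t-\Lambda_{t-n}\to0$ uniformly on
bounded subsets of $L^2$.

Let $f$ be a Schwartz function. In Theorem \ref{Thm-Speckle} $(i)$, the limiting values at
points $x\ne x'$ are independent. By dominated convergence, the first two moments of
$\Lambda_t(U(t)f)$ tend to $\Lambda(|f|_2)$ and $\Lambda(|f|_2)^2$. So
$\Lambda_t(U(t)f)\to\Lambda(|f|_2)$ in probability, and by \eqref{lip} this extends to all
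$f\in L^2$.

Conditioning on $\mathscr F_n$ and using $|X(n)|_2=|X_0|_2$, we deduce that
$\Lambda_t(U(t,n)X(n))\to\Lambda(|X_0|_2)$ in probability for every $n$. By part $(i)$,
$\sup_{t\ge n}|X(t)-U(t,n)X(n)|_2\to0$ a.s. as $n\to\infty$. Together with \eqref{lip}, this
proves \eqref{rayleigh}. \hfill$\square$

\section{Dispersive estimates}\label{Sec-Disp}

This section uses only the linear results of Sections \ref{Sec-Wick} and \ref{Sec-Speckle}.

\begin{proposition}\label{Prop-disp}
Let $d\ge1$, $2\le\rho<\infty$, $1\le m<\infty$ and $\sigma>0$. There is $C>0$ such that, for all
$t>0$, $K\ge1$ and $f\in L^2\cap L^{\rho'}$,
\[
 \|P_KU(t)f\|_{L^m(\Omega;L^\rho)}
 \le CK^\sigma(1+t)^\sigma\,t^{-d(\frac12-\frac1\rho)}|f|_{L^{\rho'}} .
\]
\end{proposition}

{\bf Proof.}
We may assume that $f\in C_c^\infty$ and that $m\ge\rho$ is large.

{\it The case $t\le1$.} Let $U^a$ be the propagator for the noise $aW$. Iterating Duhamel's
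formula gives $U^a(t)f(x)=e^{-a^2\mu t}\sum_na^nI_n(x)$, where $I_n(x)$ lies in the $n$-th Wiener
chaos and does not depend on $a$. Nelson's hypercontractivity theorem \cite{N} states that
$\|\sum I_n\|_{L^m(\Omega)}\le\|\sum a^nI_n\|_{L^2(\Omega)}$ for $a=\sqrt{m-1}$. By \eqref{cov}
for $U^a$, with the corresponding random shift $A^a$, we get
\[
 \|U(t)f(x)\|_{L^m(\Omega)}^2\le C_m\E|(S(t)f)(x-A^a)|^2 .
\]
Minkowski's inequality gives $\|U(t)f\|_{L^m(\Omega;L^\rho)}\le C_m|S(t)f|_{L^\rho}$. The claim
follows from the dispersive estimate for $S(t)$.

{\it The case $t\ge1$.} Suppose first that $|f|_{L^1}=1$ and that $f$ is supported in a unit ball
with centre $x_0$. Let $u=P_KU(t)f$. Applying $\iota$ to the corresponding identity for $\wt U$,
we have $U(t)f(x)=\int G(t,x,y)f(y)dy$. So \eqref{green} yields
\[
 \sup_x\|u(x)\|_{L^{2m-2}(\Omega)}\le C_mt^{-d/2}.
\]
By \eqref{cov},
\[
 \E\int\langle x-x_0\rangle^{2d}|u|^2dx
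 =\E\int\langle x-x_0+A\rangle^{2d}\Big|S(t)\chi\Big(\frac{-i\nabla+L}K\Big)f\Big|^2dx
 \le C(Kt)^{2C_0},
\]
where $C_0$ depends only on $d$. In the last step we used Plancherel's theorem, the moment
bounds for $A$ and $L$, and the fact that all derivatives of $e^{ix_0\cdot\xi}\wh f(\xi)$ are
bounded by $1$. The Cauchy--Schwarz inequality, in $\omega$ and then in $x$, gives
\[
 \E|u|_{L^m}^m\le\int\|u(x)\|_{L^2(\Omega)}\|u(x)\|_{L^{2m-2}(\Omega)}^{m-1}dx
 \le C_m(Kt)^{C_0}t^{-d(m-1)/2}.
\]
By Bernstein's inequality, $|u|_{L^\infty}\le CK^{d/m}|u|_{L^m}$. Taking $m$ large and using a
partition of unity, we obtain for all $f\in C_c^\infty$
\[
 \|P_KU(t)f\|_{L^m(\Omega;L^\infty)}\le C(Kt)^\sigma t^{-d/2}|f|_{L^1}.
\]
The Riesz--Thorin theorem for mixed norms, applied to this bound and to
$|P_KU(t)f|_2\le C|f|_2$, completes the proof. \hfill$\square$

\section{Appendix}

\subsection{Proof of Theorem \ref{Thm-GWP}}
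By (H0) we have $\sum_ke_k^2=2\mu$ and $\sum_k|\nabla e_k|^2={\rm tr}\,\Gamma$. Hence
\[
 \sum_k|e_ku|_2^2=2\mu|u|_2^2,\qquad\sum_k|e_ku|_{H^1}^2\le C|u|_{H^1}^2 .
\]

$(i)$. This is classical, see \cite{DP}. Picard iteration gives a unique solution, and It\^o's
formula shows that the inner product of two solutions is constant. Solving the equation for
an orthonormal basis and extending by linearity defines $U(t)$.

$(ii)$. {\it Local existence.} We use the truncation method of \cite{BD}. Let
$Y_T=C([0,T];H^1)\cap L^{8/3}(0,T;W^{1,4})$. By the Strichartz estimates \cite{KT}, $S(\cdot)$
maps $H^1$ into $Y_T$, and the Duhamel operator maps $L^1(0,T;H^1)$ and $L^2(0,T;W^{1,6/5})$
into $Y_T$. The stochastic Strichartz estimate \cite{BM,H} states that, for predictable $\psi_k$,
\[
 \E\Big\|\sum_k\int_0^\cdot S(\cdot-s)\psi_k\,d\beta_k\Big\|_{Y_T}^{8/3}
 \le C\,\E\Big(\int_0^T\sum_k|\psi_k|_{H^1}^2ds\Big)^{4/3}.
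\]
Since $\alpha>2$, $W^{1,4}\subset L^\infty$ and $H^1\subset L^4$, we have
\[
 |F(u)-F(u')|_{H^1}\le C(|u|_{W^{1,4}}+|u'|_{W^{1,4}})^{\alpha-1}|u-u'|_{H^1}.
\]
Multiply $F(X(t))$ by a Lipschitz cut-off of $\|X\|_{Y_t}/R$. The resulting map is Lipschitz from
$Y_T$ to $L^1(0,T;H^1)$ with constant $C_RT^{1-3(\alpha-1)/8}$, and the exponent is positive. So
the truncated equation is solved by contraction in $L^{8/3}(\Omega;Y_T)$ on successive short
intervals. Letting $R\to\infty$ gives a unique solution up to a stopping time $\tau^*$, with
$\|X\|_{Y_t}\to\infty$ as $t\uparrow\tau^*$ if $\tau^*<\infty$.

{\it Energy bound.} Let $\mathsf n=|X|^2$ and $\mathsf j=\Im(\ol X\nabla X)$. The identities
below follow by applying It\^o's formula to $P_KX$ and letting $K\to\infty$. This is justified
because $X\in Y_t$ and $F(X)\in L^1(0,t;H^1)$ for $t<\tau^*$. The mass is conserved, and
\[
 dH(X)={\rm tr}\,\Gamma\,|X_0|_2^2\,dt+2\sum_k\Big(\int\nabla e_k\cdot\mathsf j\,dx\Big)d\beta_k .
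\]
The quadratic variation of the last term has density at most $C|X_0|_2^2H(X)$. After
localization, the Burkholder--Davis--Gundy and Young inequalities give \eqref{energy} with the
supremum taken over $t<T\wedge\tau^*$. Moreover,
\[
 |F(u)|_{W^{1,6/5}}\le C|u|_{W^{1,4}}^b|u|_{H^1}^{\alpha-b},\qquad b=(\alpha-3)_+<1 .
\]
Thus the Strichartz estimates yield $\|X\|_{Y_t}\le C(\omega,T)(1+\|X\|_{Y_t}^b)$ for
$t<T\wedge\tau^*$. Hence $\tau^*=\infty$ a.s.

{\it Morawetz estimate.} We follow \cite{CKSTT}. With summation over repeated indices, the local
conservation laws are $\partial_t\mathsf n+\partial_l\mathsf j_l=0$ and
\[
 d\mathsf j_l=\Big[-\partial_j\Re(\partial_j\ol X\partial_lX)+\tfrac14\partial_l\Delta\mathsf n
 -\lambda\tfrac{\alpha-1}{\alpha+1}\partial_l|X|^{\alpha+1}\Big]dt
 +\mathsf n\sum_k\partial_le_k\,d\beta_k .
\]
There is no It\^o correction, because multiplication of $X$ by $e^{iW}$ leaves $\mathsf n$
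unchanged and adds $\mathsf n\nabla W$ to $\mathsf j$. Let $a(x)=(\ve^2+|x|^2)^{1/2}$ and
\[
 M=\iint\nabla a(x-y)\cdot\mathsf j(x)\,\mathsf n(y)\,dxdy .
\]
The martingale part of $M$ has bounded coefficients. Its drift is the integral in $(x,y)$ of
\[
 \partial_j\partial_la\,\big[\Re(\partial_j\ol X\partial_lX)(x)\mathsf n(y)
 -\mathsf j_j(x)\mathsf j_l(y)\big]
 -\tfrac14\Delta^2a\,\mathsf n(x)\mathsf n(y)
 +\lambda\tfrac{\alpha-1}{\alpha+1}\Delta a\,|X(x)|^{\alpha+1}\mathsf n(y),
\]
where the derivatives of $a$ are evaluated at $x-y$. Since $a$ is convex, the last term is
nonnegative. So is the first, after symmetrization in $x$ and $y$, by the Cauchy--Schwarz
inequality. Finally, $-\Delta^2a=15\ve^4a^{-7}$ is nonnegative and tends to $8\pi\delta_0$.
Taking expectations and letting $\ve\to0$, we obtain
\[
 2\pi\,\E\int_0^T|X|_{L^4}^4dt\le2|X_0|_2^3\sup_{t\le T}\E|\nabla X(t)|_2 .
\]
Together with \eqref{energy}, this proves \eqref{morawetz}. \hfill$\square$

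\end{document}
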